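\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\def\ep{\varepsilon}
\def\R{\mathbb{R}}
\def\A{\mathcal{A}}
\def\E{\mathsf{E}}
\def\la{\langle}
\def\ra{\rangle}
\def\pa{\partial}

\begin{document}

\title[Hydrodynamic limit of renormalized solutions]{Hydrodynamic limit of renormalized solutions of the Boltzmann equation to spherical waves in three dimensional space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We justify the compressible Euler limit for spherically symmetric DiPerna--Lions solutions of the hard sphere Boltzmann equation in $\R^3$. The only bounds uniform in the Knudsen number that we use are those on mass, energy, moment of inertia and entropy. The limit is a spherical flow whose velocity obeys a one-sided Lipschitz condition. It may contain curved centered rarefaction waves and contact discontinuities of any strength, and it may border on vacuum. The initial data may be discontinuous and far from equilibrium. The proof rests on a scale invariant inequality for the entropy flux, an interaction functional for spheres, and a convexity property of the Euler system in the mass variable.
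\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction and main results}

\subsection{Introduction}
We study the Boltzmann equation for hard spheres,
\begin{equation}\label{B}
\pa_tF^\ep+v\cdot\nabla_xF^\ep=\frac1\ep Q(F^\ep,F^\ep),\qquad t>0,\quad x,v\in\R^3,
\end{equation}
as the Knudsen number $\ep\in(0,1]$ tends to zero. The collision operator is
\[
Q(f,f)=Q^+-Q^-=\int_{\R^3}\int_{\mathbb S^2}B\,(f'f_*'-ff_*)\,d\omega\,dv_*,\qquad B=\frac{|(v-v_*)\cdot\omega|}{2\pi},
\]
where $f_*,f',f'_*$ are the values of $f$ at $v_*$ and at
\[
v'=v-[(v-v_*)\cdot\omega]\omega,\qquad v_*'=v_*+[(v-v_*)\cdot\omega]\omega .
\]
Formally $F^\ep$ approaches a local Maxwellian
\[
M_{[\rho,u,\theta]}=\rho\,(2\pi\theta)^{-3/2}e^{-|v-u|^2/(2\theta)}
\]
whose parameters solve the compressible Euler system with pressure $p=\rho\theta$.

Rigorous results go in two directions. In the first, one constructs particular solutions of \eqref{B} near a given flow. For smooth flows this was done by Nishida \cite{Ni}, Caflisch \cite{Ca}, Ukai--Asano \cite{UA}, Lachowicz \cite{La} and Guo--Jang--Jiang \cite{GJJ}. In one space dimension, shocks were treated by Yu \cite{Yu}, rarefaction waves by Xin--Zeng \cite{XZ}, contact discontinuities by Huang--Wang--Yang \cite{HWY}, and Riemann solutions by Huang--Wang--Wang--Yang \cite{HWWY} and Choe--Kang--Kim \cite{CKK}. In three dimensions, Wang--Wang--Zhou \cite{WWZ} obtained the planar rarefaction wave. Their data are prepared from a Hilbert expansion around a smoothed wave, and the ratio of the two end temperatures is less than two.

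In the second direction, one starts from the global renormalized solutions of DiPerna--Lions \cite{DL,DL2} and uses only the physical bounds. This program of Bardos--Golse--Levermore \cite{BGL} has succeeded for incompressible limits \cite{LM,GS,SR}. The compressible Euler limit is its best known open case; see \cite{SR}. Two obstacles stand in the way. Renormalized solutions are not known to conserve energy locally. Moreover, the relative entropy controls neither the energy flux $\int v|v|^2F\,dv$ nor the entropy flux $\int vF\log F\,dv$. For a recent conditional result on the BGK model see \cite{Al}. The new preprint \cite{GD} also concerns the gas dynamic limit; we have not been able to consult it and make no comparison with it.

The goal of this paper is to overcome both obstacles for spherically symmetric gas clouds in $\R^3$. In particular we obtain the limit to curved wave patterns of any strength, for solutions that start from the discontinuous data themselves.

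\subsection{Renormalized solutions}
Write $d\pi=B\,d\omega\,dv\,dv_*$. The collision rate and the entropy dissipation of $f(v)\ge0$ are
\[
\A(f)=\iint|v-v_*|ff_*\,dv\,dv_*,\qquad
D(f)=\frac14\int(f'f_*'-ff_*)\log\frac{f'f_*'}{ff_*}\,d\pi .
\]
Let $H(F)=\iint F\log F\,dx\,dv$. We call $F$ \emph{symmetric} if $F(Ox,Ov)=F(x,v)$ for every orthogonal matrix $O$. A \emph{datum} is a symmetric $F\ge0$ of total mass one with
\begin{equation}\label{fin}
\iint(1+|x|^2+|v|^2+|\log F|)F\,dx\,dv<\infty .
\end{equation}

\begin{definition}\label{suit}
A \emph{suitable solution} is a symmetric renormalized solution $F\in C([0,\infty);L^1)$ of \eqref{B}, in the sense of \cite{DL}, which satisfies \eqref{fin} locally uniformly in time and has the following properties.
\begin{itemize}
\item[(S1)] $H(F(t))+\ep^{-1}\int_0^t\int D(F)\,dx\,dt'\le H(F(0))$ for all $t$.
\item[(S2)] For some measure $\mathfrak M(t)$ with values in the nonnegative symmetric matrices,
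\[
\pa_t\int F\,dv+\operatorname{div}\int vF\,dv=0,\quad
\pa_t\int vF\,dv+\operatorname{div}\Big(\int v\otimes vF\,dv+\mathfrak M\Big)=0,
\]
and $\iint|v|^2F(t)+\int\operatorname{tr}\mathfrak M(t)\le\iint|v|^2F(0)$ for a.e.\ $t$.
\item[(S3)] $\A(F)\in L^1_{\rm loc}([0,\infty)\times(\R^3\setminus\{0\}))$.
\end{itemize}
\end{definition}

Properties (S1) and (S2) are the usual ones \cite{DL2,LM}. No uniformity in $\ep$ is required in (S3).

\begin{proposition}\label{exist}
For every datum and every $\ep$, the DiPerna--Lions construction yields a global suitable solution.
\end{proposition}

Throughout the paper $F^\ep$ is any suitable solution with datum $F_0^\ep$, where for some datum $F_0$,
\begin{equation}\label{data}
\iint(1+|x|^2+|v|^2)|F_0^\ep-F_0|\,dx\,dv\to0,\qquad H(F_0^\ep)\to H(F_0).
\end{equation}
The choice $F_0^\ep=F_0$ is allowed. We assume that one of the following holds:
\begin{itemize}
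\item[(I)] $F_0$ is a local Maxwellian, possibly with vacuum;
\item[(II)] $F_0\le C(1+|x|)^{-6}(1+|v|)^{-7}$.
\end{itemize}
We denote the density, radial velocity and temperature of $F_0$ by $\rho_0,u_0,\theta_0$.

Let $\rho^\ep=\int F^\ep dv$. The mass variable and its inverse are
\[
m^\ep(t,z)=\int_{|x|<z}\rho^\ep\,dx,\qquad r^\ep(t,m)=\inf\{z:m^\ep(t,z)>m\},\quad 0<m<1 .
\]
The specific entropy $s^\ep(t,m)$ is the value of $-(\rho^\ep)^{-1}\int F^\ep\log F^\ep dv$ at $|x|=r^\ep(t,m)$. Let $R_0(m)$ be the inverse mass function of $\rho_0$, and put
\[
U_0=u_0(R_0),\qquad \Theta_0=\theta_0(R_0),\qquad S=\log\frac{(2\pi e\,\Theta_0)^{3/2}}{\rho_0(R_0)} .
\]
Thus $S$ is the specific entropy of the local Maxwellian with the same moments as $F_0$. By \eqref{fin}, $S\in L^1(0,1)$.

\subsection{Spherical waves}
A spherical Euler flow is described by the radius $R(t,m)$ of the sphere that encloses the mass $m$. In the absence of shocks each sphere keeps its entropy. Its temperature is then
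\begin{equation}\label{eos}
\Theta=\vartheta(S,R,R_m),\qquad \vartheta(s,r,w):=\frac{e^{2s/3}}{2\pi e\,(4\pi r^2w)^{2/3}},
\end{equation}
and the Euler system reduces to
\begin{equation}\label{Eu}
R_{tt}+P_m=\frac{2\Theta}{R},\qquad P:=\frac{\Theta}{R_m}=4\pi R^2p .
\end{equation}

\begin{definition}\label{flow}
Let $R_0\in W^{1,1}_{\rm loc}(0,1)$. A \emph{shock-free flow} on $[0,T]$ is a function $R\in W^{2,1}(0,T;L^2(0,1))$ with $U:=R_t\in L^1(0,T;W^{1,1}_{\rm loc}(0,1))$ and $(R,U)(0)=(R_0,U_0)$, such that:
\begin{itemize}
\item[(i)] $U\ge-\lambda R$ and $U_m\ge-\lambda R_m$ for some constant $\lambda>0$;
\item[(ii)] for a.e.\ $t$, $P(t,\cdot)\in W_0^{1,1}(0,1)$ and \eqref{Eu} holds.
\end{itemize}
Its Eulerian fields are $\rho=(4\pi R^2R_m)^{-1}$, $u=Ux/|x|$ and $\theta=\Theta$ at $|x|=R(t,m)$, with $\rho=0$ elsewhere.
\end{definition}

Condition (i) says that $\nabla_xu\ge-\lambda I$, and it implies $R,R_m>0$. The boundary conditions in (ii) say that no force acts at the center or at the edge of the gas. Neither $\rho$ nor $\theta$ has to be continuous, bounded, or bounded away from zero. Here are two examples.

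\smallskip
\noindent\emph{Example A.} Let $\rho_0$ be positive on a ball and zero outside it, with no regularity. Let $u_0=0$ and $(\rho_0\theta_0)(r)=\int_r^\infty z\rho_0(z)\,dz$. Then $R=\sqrt{1+t^2}\,R_0$ is a shock-free flow for all time. It has a vacuum boundary and can have infinitely many contact discontinuities.

\smallskip
\noindent\emph{Example B (spherical Riemann problem).} Let the initial fields be smooth on each side of the sphere $|x|=1$, up to that sphere, with $\rho_0,\theta_0>0$. Let them equal $(ce^{-|x|^2},0,1)$ for large $|x|$, where the solution is an explicit expanding Gaussian. Suppose that the planar Riemann problem for the two traces at $|x|=1$ is solved by rarefaction waves and a contact discontinuity, without vacuum. The classical local theory \cite{LY} gives a piecewise smooth solution with this wave pattern on some interval $[0,T]$. Its pressure and velocity are continuous for $t>0$. Outside the fans $\nabla_xu$ is bounded. Inside the fans $U_m>0$ and $R_{tt}=O(1/t)$, and the fans contain mass $O(t)$. Hence $\|R_{tt}\|_{L^2}=O(t^{-1/2})$, and the solution is a shock-free flow.

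\subsection{Main results}
The first theorem does not involve an Euler solution. It holds for all times, also after shocks have formed or the gas has imploded.

\begin{theorem}[Minimum principle for the entropy]\label{thmS}
For $0<t_0<T<\infty$ and $0\le\psi\in C_c^1(0,1)$,
\[
\liminf_{\ep\to0}\ \inf_{t_0\le t\le T}\int_0^1\psi\,s^\ep(t,m)\,dm\ \ge\ \int_0^1\psi\,S\,dm .
\]
\end{theorem}

\begin{theorem}[Compressible Euler limit]\label{main}
Let $F^\ep$ be any suitable solutions whose data satisfy \eqref{data} and either {\rm(I)} or {\rm(II)}. Suppose that a shock-free flow $(\rho,u,\theta)$ with data $(\rho_0,u_0,\theta_0)$ exists on $[0,T]$. Then for $0<t_0<t_1<T$,
\[
\lim_{\ep\to0}\ \sup_{t_0\le t\le t_1}\iint_{\R^3\times\R^3}(1+|v|^2)\,\big|F^\ep-M_{[\rho,u,\theta]}\big|(t,x,v)\,dx\,dv=0 .
\]
\end{theorem}

\begin{corollary}[Hydrodynamic limit to curved wave patterns]
In Example B, let $F^\ep$ be any suitable solution whose datum is exactly the discontinuous local Maxwellian. Then $F^\ep$ converges, as in Theorem \ref{main}, to the flow with curved centered rarefaction waves and a curved contact discontinuity. The strengths of the waves are arbitrary.
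\end{corollary}

\begin{remark}
We assume no bound on higher moments or on the macroscopic fields of $F^\ep$, and no local conservation of energy. The solutions may be singular at the origin and need not be unique. In case (II) the datum can be far from equilibrium, so $t=0$ has to be excluded because of the initial layer.
\end{remark}

\begin{remark}
The theorem is limited to hard spheres, symmetric solutions and flows without shocks, and it gives no rate. The problem without symmetry remains open. The theorem of \cite{WWZ}, which covers other kernels and small non-symmetric remainders, is not a special case of ours.
\end{remark}

Let us describe the proof. We never estimate the energy flux. Instead we show that entropy cannot pass from one mass shell to another. The entropy flux relative to the gas, multiplied by the density, is
\[
J(f)=\iint(v-v_*)\,ff_*\log f\,dv\,dv_* .
\]
We prove that
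\begin{equation}\label{key}
|J(f)|\le C\big(\sqrt{\A(f)D(f)}+D(f)\big)
\end{equation}
with an absolute constant. Since $\iint D\,dx\,dt=O(\ep)$, it then suffices to show that $\iint\A\,dx\,dt=o(1/\ep)$ away from the origin. There is no room to lose anything in the square root.

In slab geometry the collision rate is estimated by the interaction functionals of Bony \cite{Bo} and Cercignani \cite{Ce}. We follow Zhu \cite{Zh} in using the sign of the relative velocity, and in closing the estimate by the entropy dissipation. For spheres the centrifugal force adds a singular term to that functional. We remove it by counting sign changes among the coefficients of the quadratic polynomial $t\mapsto|x+tv|^2-|\bar x+t\bar v|^2$.

Finally we identify the limit by a relative energy argument in the spirit of Dafermos \cite{Da} and DiPerna \cite{Di}. It uses the displacement convexity of the internal energy, due to McCann \cite{Mc}. The work of the pressure against a nonnegative increasing test function is convex as well. For this reason lower semicontinuity is all that is needed to pass to the limit in the momentum equation.

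Section 2 states the auxiliary results. Section 3 proves Proposition \ref{exist} and Theorem \ref{thmS}, and Section 4 proves Theorem \ref{main}. The Appendix contains the proofs of \eqref{key} and of a semicontinuity lemma.

\smallskip
\noindent{\bf Notations.} We write $\la v\ra=1+|v|$, $\varrho=|v-v_*|$ and $\nu_f(v)=\int\varrho f_*\,dv_*$. The scalar product and norm of $L^2(0,1)$ are $\la\cdot,\cdot\ra$ and $\|\cdot\|$. The positive and negative parts of the logarithm are $\log_\pm\ge0$. Constants $C,c>0$ are independent of $\ep$.

\section{Preliminaries}

The measure $d\pi$ is invariant under the exchange of $(v,v_*)$ and $(v',v_*')$. For fixed $v,v_*$ let $\E$ denote the mean with respect to the probability measure $B\,d\omega/\varrho$. Under this measure each of $v',v_*'$ is uniformly distributed on the sphere with diameter $[v,v_*]$.

For $\Phi\ge0$ one has $a\Phi\le(a-b)\log(a/b)+b(e^\Phi-1)$. Hence
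\begin{equation}\label{Y}
\int ff_*\Phi\,d\pi\le4D(f)+\int f'f_*'(e^\Phi-1)\,d\pi .
\end{equation}
For a unit vector $n$, take $\Phi=|(v'-v'_*)\cdot n|/\varrho$. Then $\E\Phi=\frac12$ and $e^\Phi-1\le2\Phi$, so
\begin{equation}\label{iso}
\A\le8D+4\A_n,\qquad \A_n(f):=\iint|(v-v_*)\cdot n|\,ff_*\,dv\,dv_* .
\end{equation}
The inequality $4(\sqrt a-\sqrt b)^2\le(a-b)\log(a/b)$ and the Cauchy--Schwarz inequality give
\begin{equation}\label{Q1}
\int|Q(f,f)|\,dv\le\int|f'f_*'-ff_*|\,d\pi\le2\sqrt{\A D}.
\end{equation}

We call $f\ge0$ \emph{normalized} if $\int f=1$, $\int vf=0$ and $\A(f)=1$. There is exactly one normalized Maxwellian, denoted by $M$. If $f$ has mass $\rho>0$ and mean velocity $u$, then with $l=\A(f)/\rho^2$ the function $\rho^{-1}l^3f(u+lv)$ is normalized. Its dissipation is $D(f)/\A(f)$. We also use the entropy power
\[
\hat\theta(f)=\frac1{2\pi e}\exp\Big(-\frac23\int\frac f\rho\log\frac f\rho\,dv\Big).
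\]
If $\theta$ is the temperature of $f$, then $\frac32\log(\theta/\hat\theta)$ is the relative entropy of $f/\rho$ with respect to $M_{[1,u,\theta]}$. In particular $\hat\theta\le\theta$.

The next two results are proved in the Appendix.

\begin{proposition}\label{flux}
Let $f\ge0$, $0<\int\la v\ra f\,dv<\infty$ and $D(f)<\infty$. The following hold with absolute constants.
\begin{itemize}
\item[(a)] $\A\ge c\rho^2\hat\theta^{1/2}$, and for some number $a=a(f)$,
\[
\int ff_*\big\{|\log f-a|+(\log f'-a)_+\big\}\,d\pi\le C(\A+D).
\]
\item[(b)] The inequality \eqref{key} holds.
\item[(c)] If $f_n$ are normalized and $D(f_n)\to0$, then $f_n\to M$ and $f_n\log f_n\to M\log M$ in $L^1$.
\end{itemize}
\end{proposition}

\begin{lemma}\label{lsc}
Let $\Omega$ be an open interval or rectangle. Let $s_n,S$ and $r_n,r,w_n>0$ be locally integrable on $\Omega$. Let $\mu\ge0$ be a Radon measure whose absolutely continuous part has density $w$. Assume that $r_n\to r$ in $L^1_{\rm loc}$, that $(s_n)_+$ is locally uniformly integrable, and that
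\[
\liminf\int\psi s_n\ge\int\psi S,\qquad \limsup\int\psi w_n\le\int\psi\,d\mu
\]
whenever $0\le\psi\in C^1_c(\Omega)$ is a product of functions of one variable. Let $1_{E_n}\to1$ in $L^1_{\rm loc}$. Then for $\Gamma\in\{\vartheta,\vartheta/w,\vartheta/r\}$ and every continuous $g\ge0$,
\[
\liminf\int_{E_n}g\,\Gamma(s_n,r_n,w_n)\ge\int_\Omega g\,\Gamma(S,r,w).
\]
\end{lemma}

We next record the uniform bounds. Test (S2) with cut-offs of $|x|^2$ and $x$. This gives
\[
\frac d{dt}\iint|x|^2F^\ep=2\iint x\cdot vF^\ep,\qquad \frac d{dt}\iint x\cdot vF^\ep\le\iint|v|^2F_0^\ep .
\]
The energy inequality holds for every $t$ by Fatou's lemma. Therefore, for $0\le t\le t_*$,
\begin{equation}\label{vir}
\iint|x+(t_*-t)v|^2F^\ep(t)\le\iint|x+t_*v|^2F_0^\ep .
\end{equation}
Together with (S1), these bounds give in the usual way, for each $T$,
\begin{equation}\label{unif}
\sup_{t\le T}\iint(1+|x|^2+|v|^2+|\log F^\ep|)F^\ep\le C,\qquad \int_0^T\!\!\int D(F^\ep)\,dx\,dt\le C\ep .
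\end{equation}
So $F^\ep(t)$ and $\rho^\ep(t)$ are tight and uniformly integrable. In particular, for compact $K\subset(0,1)$, the set $\{x:m^\ep(t,|x|)\in K\}$ lies in a compact subset of $\R^3\setminus\{0\}$ independent of $\ep$ and of $t\le T$.

Let $\xi=v\cdot x/|x|$. Let $u^\ep$ and $\theta_\parallel^\ep$ be the mean and variance of $\xi$ under $F^\ep dv/\rho^\ep$. Let $\theta^\ep_\perp$ be the variance of a tangential component of $v$, and let $\theta^\ep=(\theta_\parallel^\ep+2\theta_\perp^\ep)/3$. Put $w^\ep=(4\pi|x|^2\rho^\ep)^{-1}$. We regard all of these as functions of $(t,m)$ by setting $|x|=r^\ep(t,m)$; this turns $\rho^\ep dx$ into $dm$. Then
\begin{equation}\label{hat}
\hat\theta(F^\ep)=\vartheta(s^\ep,r^\ep,w^\ep)\le\theta^\ep .
\end{equation}
From the identity $\int_0^1\psi r^\ep dm=\int_0^\infty\int_{m^\ep(t,z)}^1\psi\,dm\,dz$ and the conservation of mass we get
\begin{equation}\label{lag}
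\pa_tr^\ep=u^\ep,\qquad \int\psi w^\ep dm\le\int_0^\infty\psi(m^\ep)\,dz=-\int\psi'r^\ep dm
\end{equation}
for $0\le\psi\in C_c^1(0,1)$. Uniformly for $t\le T$, the functions $r^\ep,u^\ep$ are bounded in $L^2(0,1)$, the functions $\theta^\ep,s^\ep$ in $L^1(0,1)$, and $w^\ep$ in $L^1_{\rm loc}(0,1)$. By \eqref{hat},
\[
s^\ep\le\tfrac32\log\theta^\ep+\log w^\ep+2\log r^\ep+C .
\]
Hence $(s^\ep)_+$ is locally uniformly integrable in $m$, uniformly in $t\le T$.

\section{Estimates on the entropy}

We begin with the collision rate.

\begin{lemma}\label{rate}
Let $\chi\in C_c^\infty(0,\infty)$ with $0\le\chi\le1$, and let $T<\infty$. Then
\[
X^\ep:=\int_0^T\!\!\int\chi(|x|)^2\A(F^\ep)\,dx\,dt=o(1/\ep).
\]
\end{lemma}

\begin{proof}
By (S3), $F=F^\ep$ solves $(\pa_t+v\cdot\nabla_x)F=q:=Q(F,F)/\ep$ in distributions away from the origin, and $\chi q\in L^1$. For two phase points $(x,v)$ and $(\bar x,\bar v)$ put
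\[
a=|x|^2-|\bar x|^2,\qquad b=x\cdot v-\bar x\cdot\bar v,\qquad c=|v|^2-|\bar v|^2 .
\]
The operator $\mathcal T=v\cdot\nabla_x+\bar v\cdot\nabla_{\bar x}$ satisfies $\mathcal Ta=2b$, $\mathcal Tb=c$ and $\mathcal Tc=0$. Let $\sigma$ be smooth, odd and nondecreasing, with $\sigma=1$ on $[1,\infty)$. Put $\sigma_\delta=\sigma(\cdot/\delta)$ and
\[
K=(\sigma_\delta(a)+\operatorname{sgn}c)\,\sigma_\delta(b).
\]
Then $|K|\le2$, and
\begin{equation}\label{TK}
\mathcal TK=2b\,\sigma_\delta(b)\sigma_\delta'(a)+\sigma_\delta'(b)\big(c\,\sigma_\delta(a)+|c|\big)\ge2b\,\sigma_\delta(b)\sigma_\delta'(a)\ge0 .
\end{equation}
Choose $\eta\in C_c^\infty(-1,1)$ with $0\le\eta\le1=\eta(0)$. For $L>0$ let
\[
Z=\chi(|x|)\chi(|\bar x|)\,\eta\big((|x|-|\bar x|)/L\big).
\]
Let $\mu_L$ be the supremum, over $\ep$, $t\le T$ and $z$, of the mass of $\rho^\ep(t)$ in the set $\{|x|\in\operatorname{supp}\chi,\ ||x|-z|\le L\}$. By uniform integrability, $\mu_L\to0$ as $L\to0$.

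Write $\bar F=F(t,\bar x,\bar v)$ and differentiate $\int ZKF\bar F$ in time. Since $|\mathcal TZ|\le C_L(|v|+|\bar v|)$, we find from \eqref{TK} that
\[
\int_0^T\!\!\int Z\,2b\,\sigma_\delta(b)\sigma_\delta'(a)F\bar F\le C_L+4\mu_L\|\chi q\|_{L^1}.
\]
As $\delta\to0$, $\sigma_\delta'(a)$ tends to $|x|^{-1}$ times the Dirac mass at $|\bar x|=|x|$, where $b=|x|(\xi-\bar\xi)$. More precisely, consider the joint density of $(|\bar x|,\bar\xi)$ under $\bar F$ as a function of the radius with values in $L^1(\la\bar\xi\ra d\bar\xi)$. The integral in $(\bar x,\bar v)$ converges whenever $|x|$ is a Lebesgue point of this function. By Fatou's lemma,
\begin{equation}\label{cross}
8\pi\int_0^T\!\!\int\chi^2|x|^2\A_{x/|x|}(F)\,dx\,dt\le C_L+4\mu_L\|\chi q\|_{L^1}.
\end{equation}
By \eqref{Q1} and \eqref{unif}, $\|\chi q\|_{L^1}\le C(X^\ep/\ep)^{1/2}$. Now use \eqref{iso} and the finiteness of $X^\ep$ to get
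\begin{equation}\label{X}
X^\ep\le C_L+C\mu_L^2/\ep ,
\end{equation}
with $C$ independent of $L$. Multiply by $\ep$, let $\ep\to0$, and then let $L\to0$.
\end{proof}

\noindent{\bf Proof of Proposition \ref{exist}.}
Fix $\ep$. As in \cite{DL}, regularize the datum, here in a symmetric way, and multiply $B$ by the factor
\[
\kappa_n=(1+\rho/n)^{-1}\min\{1,n/\varrho\}.
\]
The resulting problems have unique solutions $F_n$, which are therefore symmetric. By \cite{DL,DL2}, a subsequence converges weakly to a renormalized solution $F$ satisfying (S1), and the velocity averages converge strongly. Property (S2) follows as in \cite{LM}: the measure $\mathfrak M$ is the weak limit of $\int v\otimes v\,(F_n-F)\,dv$.

Let $\A^{(n)}$ and $D^{(n)}$ be the collision rate and the dissipation with the factor $\kappa_n$. This factor is at most one and does not change in a collision. Hence \eqref{Q1} holds for the modified quantities, and $\A^{(n)}\le8D^{(n)}+4\A_{x/|x|}$. Also $\A^{(n)}\le n^2\rho$ is integrable. The proof of \eqref{cross} and \eqref{X} therefore bounds $\iint\chi^2\A_{x/|x|}(F_n)$ uniformly in $n$. Since
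\[
\A_{x/|x|}(F)=2\int_\R\Big(\int_{\xi<y}F\,dv\Big)\Big(\int_{\xi>y}F\,dv\Big)dy,
\]
the bound passes to the limit by Fatou's lemma. Then \eqref{iso} gives (S3). $\hfill\Box$

\medskip
Definition \ref{suit} contains no local entropy inequality, so we have to derive one. Write $h(f)=\int f\log f\,dv$.

\begin{lemma}\label{Hthm}
Let $0\le\psi\in C_c^1(0,1)$. With $F=F^\ep$ and $m=m^\ep(t,|x|)$, we have for all $t$
\[
\Big[\int\psi(m)h(F)\,dx\Big]_0^t+\frac1\ep\int_0^t\!\!\int\psi(m)D(F)
\le4\pi\int_0^t\!\!\int\psi'(m)\,|x|\,x\cdot J(F).
\]
\end{lemma}

\begin{proof}
The function $\psi(m)$ is continuous, belongs to $W^{1,1}$, and is supported in a region where $Q^\pm(F,F)\in L^1$. Moreover
\[
(\pa_t+v\cdot\nabla_x)m=4\pi|x|^2\int(\xi-\xi_*)F_*\,dv_* .
\]
Let $\beta\in C^1$ have a bounded derivative and $\beta(0)=0$. We claim that
\begin{multline}\label{beta}
\Big[\iint\psi(m)\beta(F)\Big]_0^t=\frac1\ep\int_0^t\!\!\iint\psi(m)\beta'(F)Q(F,F)\\
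+4\pi\int_0^t\!\!\int\psi'(m)|x|^2\iint(\xi-\xi_*)\beta(F)F_* .
\end{multline}
Suppose first that $\beta$ is bounded, and insert a cut-off in $v$. Then the density and the flux in the equation for $\beta(F)$ are bounded, so $\psi(m)$ is an admissible test function. Both restrictions are removed by dominated convergence, because $|\beta(F)|\le CF$ and $\A(F)$ is integrable on the support. This proves \eqref{beta}.

Let $T_n$ be the truncation to $[-n,n]$, and take $\beta_n'(z)=T_n(\log z)$. Then $\beta_n(z)=z\,b_n(\log z)$, where $b_n(y)=\int_0^1T_n(y+\log\tau)\,d\tau$ is $1$-Lipschitz and tends to $y-1$. Since $\int\psi(m)\rho^\ep dx$ is constant in time, the left side of \eqref{beta} tends to $[\int\psi(m)h(F)\,dx]_0^t$.

Let $a$ be the number from Proposition \ref{flux}(a) at the point $(t,x)$. By antisymmetry, the inner integral in the last term of \eqref{beta} equals
\[
\iint(\xi-\xi_*)FF_*\big(b_n(\log F)-b_n(a)\big).
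\]
It is bounded by $C(\A+D)$ and converges to $J\cdot x/|x|$.

Finally, with $y=T_n(\log F)$,
\[
-\int\beta_n'(F)Q\,dv=\frac12\int_{FF_*>F'F_*'}(FF_*-F'F_*')(y+y_*-y'-y_*')\,d\pi .
\]
The integrand is bounded below by
\[
-FF_*\big\{|\log F-a|+|\log F_*-a|+(\log F'-a)_++(\log F_*'-a)_+\big\},
\]
whose integral is at least $-C(\A+D)$. Fatou's lemma, applied first in the velocities and then in $(t,x)$, completes the proof.
\end{proof}

In case (II) we also need the entropy produced in the initial layer. Let $m_0$ be the mass function of $\rho_0$, and let $M_0$ be the local Maxwellian with the moments of $F_0$.

\begin{lemma}\label{layer}
Assume {\rm(II)}. For $t_0>0$ and $0\le\psi\in C_c^1(0,1)$,
\[
\liminf_{\ep\to0}\frac1\ep\int_0^{t_0}\!\!\int\psi(m^\ep)D(F^\ep)\,dx\,dt\ge\int\psi(m_0)\big(h(F_0)-h(M_0)\big)dx .
\]
\end{lemma}

\begin{proof}
For each $x$ let $G(\tau,x,\cdot)$ be the energy conserving solution of $\pa_\tau G=Q(G,G)$ with datum $F_0(x,\cdot)$; see \cite{MW}. We use three known facts about it. It satisfies the identity $h(G(\tau))+\int_0^\tau D(G)=h(F_0)$ \cite{Lu}. Its third moment is bounded uniformly in $\tau$ \cite{El}. Finally, $\|\la v\ra^7G(\tau)\|_{L^\infty_v}\le e^{C(1+\tau)}\|\la v\ra^7F_0\|_{L^\infty_v}$, where $C$ depends only on a bound for the relative entropy of $F_0(x,\cdot)$ with respect to a fixed Maxwellian. This last fact is the homogeneous case of \cite[Theorem 1.1]{Zh}. So $G\le C\la x\ra^{-6}\la v\ra^{-7}$ on bounded intervals of $\tau$.

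Fix $x$ with $\rho_0>0$, and choose $\tau_n\to\infty$ with $D(G(\tau_n))\to0$. Since $h(G)$ decreases, $\A(G)$ is bounded below by Proposition \ref{flux}(a). Part (c) of that proposition and the bound on the third moment give $\hat\theta(G(\tau_n))\to\theta_0$. Hence
\begin{equation}\label{hom}
\int_0^\infty D(G)\,d\tau=h(F_0)-h(M_0).
\end{equation}

We now show that $f(\tau):=F^\ep(\ep\tau)$ converges to $G(\tau)$ in the norm
\[
|\!|\!|g|\!|\!|=\iint(1+|v|^2)|g|\,dx\,dv .
\]
The argument is a one-sided form of the usual $L^1$ stability estimate; compare \cite{Li,MW}. Put $\tilde G(\tau,x,v)=G(\tau,x-\ep\tau v,v)$. By continuity of translations, $|\!|\!|\la v\ra(\tilde G-G)|\!|\!|\to0$, and $(\pa_\tau+\ep v\cdot\nabla_x)\tilde G-Q(G,G)$ tends to zero in $|\!|\!|\cdot|\!|\!|$. Both limits hold boundedly on bounded intervals of $\tau$. Renormalized solutions satisfy the equation along almost every characteristic \cite{DL}. Hence along these lines
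\[
(\pa_\tau+\ep v\cdot\nabla_x)(\tilde G-f)_+=1_{\tilde G>f}\big(Q(G,G)-Q(f,f)\big)+o(1).
\]
Let $g=(G-f)_+$. Since $GG_*-ff_*\le gG_*+Gg_*$, the gain terms, integrated against $1+|v|^2$, contribute at most
\[
\iint gG_*(2+|v|^2+|v_*|^2)\,d\pi\,dx\le|\!|\!|g\,\nu_G|\!|\!|+C|\!|\!|g|\!|\!| .
\]
On the set $\{\tilde G>f\}$ the loss terms satisfy
\[
f\nu_f-G\nu_G\le\tilde G\,\nu_{|f-G|}-(\tilde G-f)\nu_G+|\tilde G-G|\nu_G .
\]
The middle term cancels $|\!|\!|g\,\nu_G|\!|\!|$ up to $o(1)$. Therefore
\[
|\!|\!|g(\tau)|\!|\!|\le o(1)+C\int_0^\tau|\!|\!|f-G|\!|\!| .
\]
The conservation of mass and the energy inequality give $|\!|\!|f-G|\!|\!|\le2|\!|\!|g|\!|\!|+o(1)$. By Gronwall's inequality, $f\to G$.

Pass to a subsequence along which $f\to G$ almost everywhere. Fatou's lemma on $0\le t\le\ep\tau$ bounds the left side in the lemma from below by $\int_0^\tau\int\psi(m_0)D(G)$. Let $\tau\to\infty$ and use \eqref{hom}.
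\end{proof}

\noindent{\bf Proof of Theorem \ref{thmS}.}
Choose $\chi$ equal to one on the support of $\psi(m^\ep)$ for all $\ep$ and $t\le T$. By \eqref{key}, \eqref{unif} and Lemma \ref{rate}, the right side in Lemma \ref{Hthm} is at most
\[
C\big(\sqrt{\ep X^\ep}+\ep\big)=o(1).
\]
By \eqref{data} and Scheff\'e's lemma, $F_0^\ep\log F_0^\ep\to F_0\log F_0$ in $L^1$. Also $m^\ep(0,\cdot)\to m_0$ uniformly. In case (I) we drop the dissipation, and in case (II) we use Lemma \ref{layer}. In both cases, uniformly for $t_0\le t\le T$,
\[
-\int\psi s^\ep dm=\int\psi(m^\ep)h(F^\ep)\,dx\le\int\psi(m_0)h(M_0)\,dx+o(1).
\]
The last integral equals $-\int\psi S\,dm$. $\hfill\Box$

\section{Proof of the main theorem}

\subsection{Inequalities for the limit}
Call $\varphi(t,m)$ \emph{monotone} if it is nonnegative, and nondecreasing in $m$.

\begin{lemma}\label{mom}
Let $\varphi\in C^1([0,T]\times[0,1])$ be monotone and vanish near $m=0$. Then for $0\le t\le t'\le T$,
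\[
\big[\la u^\ep,\varphi\ra\big]_t^{t'}\ge\int_t^{t'}\Big\{\la u^\ep,\varphi_t\ra+\int_0^1\Big(\frac{\theta^\ep_\parallel\varphi_m}{w^\ep}+\frac{2\theta_\perp^\ep\varphi}{r^\ep}\Big)dm\Big\}.
\]
\end{lemma}

\begin{proof}
We work with the radius $z=|x|$, and put $\mathsf n=4\pi z^2\rho^\ep$ and $\mathsf j=\mathsf nu^\ep$. Testing (S2) with radial vector fields gives
\[
\pa_t\mathsf j+\pa_z\mathsf T=\mathsf K\qquad(z>0).
\]
Here $\mathsf T\ge\mathsf n((u^\ep)^2+\theta_\parallel^\ep)$ and $z\mathsf K\ge2\mathsf n\theta_\perp^\ep$ are measures of bounded mass. Denote mollification in $z$ by a subscript $\delta$. For small $\delta$, the function $\varphi(t,m^\ep_\delta)$ vanishes on a fixed neighborhood of $z=0$. We have $\pa_zm^\ep_\delta=\mathsf n_\delta$ and $\pa_tm_\delta^\ep=-\mathsf j_\delta$. Therefore
\[
\frac d{dt}\int\varphi(t,m_\delta^\ep)\,\mathsf j_\delta\,dz=\int\big\{\varphi_t\mathsf j_\delta+\varphi_m(\mathsf n_\delta\mathsf T_\delta-\mathsf j_\delta^2)+\varphi\mathsf K_\delta\big\}dz .
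\]
By the Cauchy--Schwarz inequality, $\mathsf n_\delta\mathsf T_\delta-\mathsf j_\delta^2\ge\mathsf n_\delta(\mathsf n\theta_\parallel^\ep)_\delta$. Integrate in time, let $\delta\to0$ using Fatou's lemma, and change variables to $m$.
\end{proof}

The functions $r^\ep$ are monotone, and by \eqref{lag} they are bounded in $W^{1,\infty}(0,T;L^2)$. Along a subsequence, therefore,
\[
r^\ep\to r\ \text{ in }C([0,T];L^1),\qquad u^\ep\rightharpoonup r_t\ \text{ weakly-}*\text{ in }L^\infty(0,T;L^2).
\]
The limit $r$ is monotone and positive, and $r(0)=R_0$. We write $r_m$ for its almost everywhere derivative, and define
\[
\mathcal G_\varphi(r)=\int_0^1\vartheta(S,r,r_m)\Big(\frac{\varphi_m}{r_m}+\frac{2\varphi}r\Big)dm .
\]

\begin{proposition}\label{lim}
For every $t_*>0$ and a.e.\ $t<\min\{t_*,T\}$, with $\alpha=t_*-t$,
\begin{equation}\label{EE}
\|r+\alpha r_t\|^2+3\alpha^2\int\vartheta(S,r,r_m)\,dm\le\|R_0+t_*U_0\|^2+3t_*^2\int\Theta_0\,dm .
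\end{equation}
For every monotone $\varphi\in W^{1,1}(0,T;L^2)$ with $\varphi(T)=0$,
\begin{equation}\label{MM}
-\la U_0,\varphi(0)\ra-\int_0^T\la r_t,\varphi_t\ra\,dt\ge\int_0^T\mathcal G_\varphi(r)\,dt .
\end{equation}
\end{proposition}

\begin{proof}
By Theorem \ref{thmS} and \eqref{lag}, Lemma \ref{lsc} applies on $(0,T)\times(0,1)$ with $\mu=\pa_mr$. The left side of \eqref{vir} equals $\|r^\ep+\alpha u^\ep\|^2+3\alpha^2\int\theta^\ep dm$. Multiply \eqref{vir} by a nonnegative continuous function of $t$ and integrate. Then \eqref{hat} and Lemma \ref{lsc} give \eqref{EE}.

Let $E_\ep$ be the set of $(t,m)$ where $D(F^\ep)\le\sqrt\ep\,\A(F^\ep)$. The ratios $\theta_\parallel/\hat\theta$ and $\theta_\perp/\hat\theta$ are unchanged by normalization. So Proposition \ref{flux}(c) and Fatou's lemma give
\[
\theta_\parallel^\ep,\ \theta^\ep_\perp\ge(1-o(1))\,\vartheta(s^\ep,r^\ep,w^\ep)\quad\text{uniformly on }E_\ep .
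\]
On the complement, Proposition \ref{flux}(a) and \eqref{unif} give
\[
\iint_{E_\ep^c}e^{s^\ep/3}\big((r^\ep)^2w^\ep\big)^{-4/3}dm\,dt\le C\iint_{E_\ep^c}\frac{\A}{\rho^\ep}\,dm\,dt\le C\sqrt\ep .
\]
Since $s^\ep,r^\ep,w^\ep$ are bounded in $L^1_{\rm loc}$, Chebyshev's inequality shows that $|E_\ep^c|\to0$. Lemmas \ref{mom} and \ref{lsc} now give \eqref{MM} for the test functions of Lemma \ref{mom}.

For general $\varphi$, extend it by zero to $m<0$ and to $t>T$. Average it over $(t+\delta,t+2\delta)\times(m-2\delta,m-\delta)$ with a smooth weight. The result is an admissible test function. As $\delta\to0$ it converges to $\varphi$ in $W^{1,1}(0,T;L^2)$, and its $m$-derivative converges to $\varphi_m$ almost everywhere. Fatou's lemma gives \eqref{MM}.
\end{proof}

\subsection{Identification of the limit}

\begin{proposition}\label{uniq}
If $R$ is a shock-free flow on $[0,T]$, then $r=R$.
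\end{proposition}

\begin{proof}
\emph{Step 1: identities for $R$.} By \eqref{Eu}, $\int_m^1R_{tt}=P(m)+\int_m^12\Theta/R$. Write a monotone $\psi\in L^2(0,1)$ as a superposition of indicator functions. Since $P(0)=0$, we obtain
\begin{equation}\label{ibp}
\la R_{tt},\psi\ra=\int_{(0,1)}P\,d\psi+2\int\frac{\Theta\psi}R\,dm\qquad\text{for a.e.\ }t .
\end{equation}
For $t_*\in\R$ put $\alpha=t_*-t$ and
\[
\varphi=R+\alpha U,\qquad k_1=\frac{\varphi_m}{R_m},\qquad k_2=\frac\varphi R,\qquad N=\int\Theta(k_1+2k_2)\,dm .
\]
Formula \eqref{ibp} applies to $R$ and to $U+\lambda R$. By linearity, $\Theta k_1$ and $\Theta k_2$ are integrable in $(t,m)$, and
\[
\la R_{tt},\varphi\ra=N,\qquad \la R_{tt},R\ra=3\int\Theta\,dm .
\]
We have $\varphi_t=\alpha R_{tt}$. From \eqref{eos}, $\pa_t(\alpha^2\Theta)=-\frac23\alpha\Theta(k_1+2k_2)$. Hence
\begin{equation}\label{cons}
\frac d{dt}\|\varphi\|^2=2\alpha N=-\frac d{dt}\Big(3\alpha^2\int\Theta\,dm\Big).
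\end{equation}
So $R$ satisfies \eqref{EE} with equality for all $t$ and $t_*$. Comparing the coefficients of $t_*^2$, we see that $\|U\|^2+3\int\Theta\,dm$ is constant.

\smallskip
\emph{Step 2: the relative energy.} Consider the times at which $0<\alpha\le1/\lambda$. There $k_1,k_2\ge0$, so $\varphi$ is monotone. Put
\[
a=\frac{r_m}{R_m},\qquad b=\frac rR,\qquad y=r+\alpha r_t,\qquad
\mathcal E=\alpha^2\la R_{tt},r-R\ra-\la y-\varphi,\varphi\ra .
\]
Note that $\vartheta(S,r,r_m)=\Theta\,(ab^2)^{-2/3}$ and
\[
-\la y-\varphi,\varphi\ra=\tfrac12\|y-\varphi\|^2+\tfrac12\big(\|\varphi\|^2-\|y\|^2\big).
\]
By \eqref{ibp}, \eqref{EE} and Step 1,
\begin{equation}\label{pos}
\mathcal E\ge\frac12\|y-\varphi\|^2+\alpha^2\int\Theta\Big\{\frac32(ab^2)^{-2/3}+a+2b-\frac92\Big\}dm\ge\frac12\|y-\varphi\|^2 .
\end{equation}
The last step is the inequality between the arithmetic and geometric means.

\smallskip
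\emph{Step 3: $\mathcal E$ does not increase.} All derivatives below are distributions in $t$. Apply \eqref{MM} to $\varphi$ times a nonnegative test function of $t$. This gives $\frac d{dt}\la r_t,\varphi\ra\ge\la r_t,\varphi_t\ra+\mathcal G_\varphi(r)$, and so
\begin{equation}\label{d1}
\frac d{dt}\la y,\varphi\ra\ge\alpha\la y,R_{tt}\ra+\alpha\int\Theta\big\{k_1a^{-5/3}b^{-4/3}+2k_2a^{-2/3}b^{-7/3}\big\}dm .
\end{equation}
From \eqref{eos},
\[
\pa_t(\alpha^3P)=-\alpha^2P\big(\tfrac53k_1+\tfrac43k_2\big),\qquad
\pa_t\frac{\alpha^3\Theta}R=-\frac{\alpha^2\Theta}R\big(\tfrac23k_1+\tfrac73k_2\big).
\]
So $\alpha^3P$ and $\alpha^3\Theta/R$ are nonincreasing in $t$. For $\alpha^3P$ this holds at every $m$, outside a null set of times, by continuity in $m$.

Write the forward difference quotient of $\la\alpha^3R_{tt},r\ra$ as
\[
\Big\la(\alpha^3R_{tt})(t+\delta),\frac{r(t+\delta)-r(t)}\delta\Big\ra+\Big\la\frac{(\alpha^3R_{tt})(t+\delta)-(\alpha^3R_{tt})(t)}\delta,r(t)\Big\ra .
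\]
The first term tends to $\alpha^3\la R_{tt},r_t\ra$ in $L^1_{\rm loc}$. In the second term use \eqref{ibp} with $\psi=r(t)$. The integrands are nonpositive, so we may discard the singular part of $dr$ and apply Fatou's lemma. Since $\alpha^2=\alpha^3/\alpha$, we obtain
\begin{multline}\label{d2}
\frac d{dt}\big(\alpha^2\la R_{tt},r\ra\big)\le\alpha\la y,R_{tt}\ra\\
-\alpha\int\Theta\big\{k_1\big(\tfrac53a+\tfrac43b\big)+2k_2\big(\tfrac23a+\tfrac73b\big)\big\}dm .
\end{multline}
By the inequality of the means,
\[
a^{-5/3}b^{-4/3}+\tfrac53a+\tfrac43b\ge4,\qquad a^{-2/3}b^{-7/3}+\tfrac23a+\tfrac73b\ge4 .
\]
Now write
\[
\mathcal E=\big[\alpha^2\la R_{tt},r\ra-\la y,\varphi\ra\big]+\Big[\|\varphi\|^2-3\alpha^2\int\Theta\,dm\Big].
\]
By \eqref{d1} and \eqref{d2}, the derivative of the first bracket is at most $-4\alpha N$. By \eqref{cons}, the derivative of the second is $4\alpha N$. Thus $\mathcal E'\le0$.

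\smallskip
\emph{Step 4: conclusion.} Take $t_*=1/\lambda$. By \eqref{MM}, for a.e.\ small $t$,
\[
\la r_t,\varphi\ra(t)\ge\la U_0,\varphi(0)\ra+\int_0^t\la r_t,\varphi_t\ra .
\]
Also $\|r-R\|\le Ct$. Therefore $\mathcal E(t)\le o(1)+Ct\|R_{tt}(t)\|$ as $t\to0$. Because $\|R_{tt}\|$ is integrable, the essential lower limit of the right side is zero. By Steps 2 and 3, $y=\varphi$. This means that $(r-R)/\alpha$ is constant in time, so $r=R$ up to the time $\min\{1/\lambda,T\}$.

Next increase $t_*$ by $1/(2\lambda)$. The new $\mathcal E$ vanishes on the first half of its time interval, because $r=R$ there. By Steps 2 and 3, $r=R$ on the whole interval. After finitely many steps we reach $T$.
\end{proof}

\subsection{Proof of Theorem \ref{main}}
By Proposition \ref{uniq}, the whole family $r^\ep$ converges to $R$. Let $\ep_n\to0$ and $t_n\to t\in(0,T)$. It suffices to prove that $F^n=F^{\ep_n}(t_n)$ tends to $\mathcal M=M_{[\rho,u,\theta]}(t)$ in $L^1((1+|v|^2)dx\,dv)$. We use the superscript $n$ for quantities at $(\ep_n,t_n)$, and evaluate the flow at time $t$.

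Let $\psi(m)$ be $C^1$, monotone and zero near $0$. By Lemma \ref{mom}, $\la u^\ep,\psi\ra$ is nondecreasing in time. It converges weakly to the continuous function $\la U,\psi\ra$, and hence locally uniformly on $(0,T)$. Such $\psi$ span a dense subspace of $L^2$, so $u^n\rightharpoonup U$.

By Theorem \ref{thmS}, \eqref{hat}, \eqref{lag} and Lemma \ref{lsc} on $(0,1)$, we have $\liminf\int g\theta^n\ge\int g\Theta$ for all continuous $g\ge0$. The energy inequality and Step 1 above give
\[
\limsup\Big(\|u^n\|^2+3\int\theta^ndm\Big)\le\|U\|^2+3\int\Theta\,dm .
\]
It follows that $u^n\to U$ in $L^2$, that $\theta^ndm\rightharpoonup\Theta\,dm$, and that the total energies converge.

Let $\phi(z)=z-1-\log z$, which is at least $(\sqrt z-1)^2$. Let $\bar\theta,\bar w$ be positive continuous functions of $m$. By \eqref{hat},
\[
\frac32\phi\Big(\frac{\theta^n}{\bar\theta}\Big)+\phi\Big(\frac{w^n}{\bar w}\Big)+\frac32\log\frac{\theta^n}{\hat\theta^n}
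=\frac{3\theta^n}{2\bar\theta}+\frac{w^n}{\bar w}-s^n+2\log r^n+\bar c ,
\]
where $\bar c$ depends only on $\bar\theta,\bar w$. Integrate against $0\le\psi\in C_c^1(0,1)$. We have just shown that $\theta^n$ converges weakly, and \eqref{lag} and Theorem \ref{thmS} control the terms with $w^n$ and $s^n$. So the upper limit is at most
\[
\int\psi\Big\{\frac32\phi\Big(\frac\Theta{\bar\theta}\Big)+\phi\Big(\frac{R_m}{\bar w}\Big)\Big\}dm .
\]
The functions $\Theta$ and $R_m$ are locally integrable. By \eqref{eos} and $S\in L^1$, so are their logarithms. Hence the last integral can be made arbitrarily small by the choice of $\bar\theta,\bar w$. We conclude that
\[
\theta^n\to\Theta,\qquad w^n\to R_m,\qquad \log(\theta^n/\hat\theta^n)\to0\qquad\text{in measure}.
\]
By the Csisz\'ar--Kullback--Pinsker inequality,
\[
F^n(r^n(m)e_1,v)/\rho^n\to M_{[1,Ue_1,\Theta]}(v)\quad\text{in }L^1((0,1)\times\R^3),
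\]
where $e_1=(1,0,0)$.

Change variables back to $x$. For every bounded continuous $g(x,v,z)$ that is symmetric in $(x,v)$, we get
\[
\iint F^ng(x,v,F^n)\,dx\,dv\to\iint\mathcal M\,g(x,v,\mathcal M)\,dx\,dv .
\]
Taking $g$ independent of $z$ and using \eqref{unif}, we find that $F^n\rightharpoonup\mathcal M$ in $L^1$. Taking $g=1/(1+z)$ then gives
\[
\iint\frac{(F^n-\mathcal M)^2}{(1+\mathcal M)^2(1+F^n)}
=\iint\Big\{\frac{\mathcal M}{1+\mathcal M}+\frac{F^n-\mathcal M}{(1+\mathcal M)^2}-\frac{F^n}{1+F^n}\Big\}\to0 .
\]
So $F^n\to\mathcal M$ locally in measure. Since the masses and the energies converge, Scheff\'e's lemma finishes the proof. $\hfill\Box$

\section{Appendix}

\noindent{\bf Proof of Proposition \ref{flux}.}
The quantities $\A$, $D$ and $J$ change by the same factor under normalization, and $\log f$ changes by an additive constant. So we may assume that $f$ is normalized and take $a=0$. By Jensen's inequality and the triangle inequality,
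\[
\int|v|f\,dv\le1,\qquad \max\{|v|,\tfrac12\}\le\nu_f(v)\le\la v\ra .
\]
Let $\ell(v)=\la v\ra\log(2+|v|)$ and $\Lambda_E=\int_E\ell f\,dv$. Write $\Lambda(L)$ for $\Lambda_{\{|v|\ge L\}}$.

\smallskip
\emph{Step 1: large velocities.} We show that
\begin{equation}\label{tail}
\Lambda(L)\le C\big(D+(1+L)^{-4}\big),\qquad L\ge0 .
\end{equation}
For $L\ge8$ use \eqref{Y} with $\Phi=1_{|v|\ge L,\,|v_*|\le2}\log(1+\varrho)$. The ball $\{|v_*|\le2\}$ carries at least half of the mass, so the left side is at least $c\Lambda(L)$. In the last integral exchange the primed and unprimed variables, and note that $\E1_{|v_*'|\le2}\le C\varrho^{-2}$. That integral is then at most $C\iint_{\varrho\ge L/2}ff_*$. Hence
\[
\Lambda(L)\le CD+C\int_{|v|\ge L/4}f\,dv .
\]
This gives first $\Lambda(0)\le C(1+D)$, and then $\Lambda(L)\le CD+CL^{-1}\Lambda(L/4)$. Four iterations give \eqref{tail}.

\smallskip
\emph{Step 2: three directions.} For each $v_*$ there is a function $G(v)\ge0$ with $\int G\,dv\le C$ such that
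\begin{equation}\label{three}
\E\log(1+f')=\E\log(1+f_*')\le\tfrac13\log G(v)+C(1+|\log\varrho|).
\end{equation}
This is a form of the subadditivity of entropy. Put
\[
\psi(\omega,y)=y^2f(v_*+y\omega)+(1+y^2)^{-1},\qquad y\in\R ,
\]
so that $\iint\psi\,dy\,d\omega=2+4\pi^2$. Define
\[
G(v)=\int_{(\mathbb S^2)^3}|\det(\omega_1,\omega_2,\omega_3)|\prod_{i=1}^3\psi\big(\omega_i,(v-v_*)\cdot\omega_i\big)\,d\omega_1d\omega_2d\omega_3 .
\]
A linear change of variables gives $\int G\,dv=(2+4\pi^2)^3$. With $y=(v-v_*)\cdot\omega$ we have
\[
1+f_*'\le(1+y^2+y^{-2})\,\psi(\omega,y),\qquad \E\log(1+y^2+y^{-2})\le C(1+|\log\varrho|).
\]
The probability density $B/\varrho$ is at most one, and $\log|\det|$ is integrable on $(\mathbb S^2)^3$. Jensen's inequality for three independent directions gives $3\,\E\log\psi\le\log G+C$. This proves \eqref{three}.

\smallskip
\emph{Step 3: the entropy of a set.} We show that for every measurable $E\subset\R^3$,
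\begin{equation}\label{set}
\int_E\la v\ra f|\log f|\,dv\le C\big(D+\Lambda_E+\Lambda_E^{3/4}\big).
\end{equation}
Since $\log_+z\le4z^{1/4}$, H\"older's inequality gives
\begin{equation}\label{hol}
\int_Eg_1\log_+\frac{g_2}{g_1}\le4\Big(\int_Eg_1\Big)^{3/4}\Big(\int g_2\Big)^{1/4}.
\end{equation}
With $g_1=\la v\ra f$ and $g_2=\la v\ra^{-4}$ we have $\log_-f\le\log_+(g_2/g_1)+5\log\la v\ra$. This proves \eqref{set} for $\log_-f$, and with \eqref{tail} it gives $\int\la v\ra f\log_-f\le C(1+D)$. The same argument with $g_1=f$ gives $\int f\log_-f\le C$. Hence $\hat\theta\le C$, which is the first assertion in (a).

For the positive part we start from
\[
\log f\le\log_+\frac{ff_*}{f'f_*'}+\log_-f_*+\log(1+f')+\log(1+f_*').
\]
Apply $\E$, and use \eqref{three} together with
\begin{equation}\label{logG}
\log G\le\log f+\log\varrho+\log_+\frac G{\varrho f}.
\end{equation}
The right side then contains only $\frac23\log f$, which we absorb pointwise. Thus
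\[
\log_+f\le3\,\E\log_+\frac{ff_*}{f'f_*'}+2\log_+\frac G{\varrho f}+3\log_-f_*+C(1+|\log\varrho|).
\]
Multiply by $\varrho ff_*$ and integrate over $v\in E$ and $v_*\in\R^3$. The left side is at least $c\int_E\la v\ra f\log_+f$. The terms on the right are estimated as follows.
\begin{itemize}
\item The first is at most $C(D+\Lambda_E)$, because $p\log_+(p/q)\le(p-q)\log(p/q)+p$.
\item The second is at most $C\Lambda_E^{3/4}$, by \eqref{hol} in $v$ and Jensen's inequality in $v_*$.
\item For the last two use $\varrho\le|v|+|v_*|$ and $\varrho(1+|\log\varrho|)\le C(\ell(v)+\ell(v_*))$. They are at most $C\Lambda_E+C(1+D)\int_Ef\le C(\Lambda_E+D)$.
\end{itemize}
This proves \eqref{set}.

Taking $E=\R^3$ gives $\int\la v\ra f|\log f|\le C(1+D)$. Then \eqref{three}, \eqref{logG} and \eqref{hol} give $\int ff_*\log_+f'\,d\pi\le C(1+D)$. So (a) is proved. Since $J=\int vf\log f\,dv$, we have also proved (b) whenever $D$ exceeds a fixed positive number.

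\smallskip
\emph{Step 4: small dissipation.} Let $f_n$ be normalized with $D(f_n)\to0$. By \eqref{tail} and \eqref{set}, $\la v\ra f_n$ is weakly compact in $L^1$. Any weak limit $f$ is normalized, and has finite energy by \eqref{tail}. By \eqref{Q1} it satisfies $ff_*=f'f_*'$. Hence $f=M$.

The convergence is strong. We use the regularity of the gain term \cite{Li,BD}, in the form
\[
\|Q^+(g,g)\|_{\dot H^1(\R^3)}\le C\|\la v\ra^2g\|_{L^2}^2 .
\]
Apply it to $g=f_n1_{\{f_n\le K,\,|v|\le K\}}$. For large $K$, the function $\la v\ra(f_n-g)$ is small in $L^1$ uniformly in $n$. So $Q^+(f_n,f_n)$ is relatively compact in $L^1_{\rm loc}$. By \eqref{Q1}, so is $\nu_{f_n}f_n$. Since $\nu_{f_n}\to\nu_M$ pointwise and $\nu_{f_n}\ge\frac12$, we get $f_n\to M$ in $L^1$.

Now let $D=D(f)$ be sufficiently small. Let $\bar M$ minimize $\|\sqrt f-\sqrt{\bar M}\|_{L^2}$ among the Maxwellians whose parameters lie in a small closed neighborhood of those of $M$. By what we have just shown, $k=\sqrt f-\sqrt{\bar M}$ is small in $L^2$ and the minimum is interior. Therefore $k$ is orthogonal to $(1,v,|v|^2)\sqrt{\bar M}$. We have
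\begin{gather*}
\sqrt{ff_*}-\sqrt{f'f_*'}=\mathcal Lk+(kk_*-k'k_*'),\\
\mathcal Lk=k\sqrt{\bar M_*}+k_*\sqrt{\bar M}-k'\sqrt{\bar M'_*}-k_*'\sqrt{\bar M'} .
\end{gather*}
Take norms in $L^2(\min\{1,\varrho^{-1}\}\,d\pi)$. The left side has norm at most $\sqrt D$, and the quadratic term has norm at most $2\|k\|_{L^2}^2$. The norm of $\mathcal Lk$ is at least $c\|k\|_{L^2}$. This is the spectral gap for the kernel with kinetic factor $\min\{\varrho,1\}$, which holds whenever that factor is bounded below for large $\varrho$ \cite{BM}. Since $k$ is small, we conclude that
\begin{equation}\label{hel}
\|k\|_{L^2}^2\le CD .
\end{equation}

\smallskip
\emph{Step 5: conclusion.} If $D=0$, then $f=\bar M$ and there is nothing to prove. Otherwise let $E=\{f>4\bar M\}$. On $E$ we have $f\le4k^2$, so $\int_Ef\le CD$. With $L=D^{-1/6}$, the bound \eqref{tail} gives
\[
\Lambda_E\le CL^2D+\Lambda(L)\le CD^{2/3}.
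\]
By \eqref{set}, $\int_E\la v\ra f(1+|\log f|)\le C\sqrt D$. By the Cauchy--Schwarz inequality, $\int_E\la v\ra^3\bar M\le C\sqrt D$. Outside $E$,
\[
|f-\bar M|+|f\log f-\bar M\log\bar M|\le C\la v\ra^2\sqrt{\bar M}\,|k| .
\]
Together with \eqref{hel}, these bounds yield
\[
\int\la v\ra\big(|f-\bar M|+|f\log f-\bar M\log\bar M|\big)dv\le C\sqrt D .
\]
Since $\bar M\to M$ as $D\to0$, this proves (c). Since $\int vf=0$, it also shows that the mean velocity $\bar u$ of $\bar M$ is $O(\sqrt D)$. Finally, $\int v\bar M\log\bar M=\bar u\int\bar M\log\bar M$, so $|J(f)|\le C\sqrt D$. This proves (b). $\hfill\Box$

\medskip
\noindent{\bf Proof of Lemma \ref{lsc}.}
Each $\Gamma$ is the exponential of a convex function, and hence is convex. It increases in $s$ and decreases in $r$ and $w$. We set $\Gamma=\infty$ for $w=0$.

We may assume that the lower limit is a finite limit. After passing to a subsequence, the measures $1_{E_n}\Gamma(s_n,r_n,w_n)$ converge weakly on the open set $\{g>0\}$ to a Radon measure $\gamma$. Let $\psi$ be a product mollifier of integral one supported in this set. By the uniform integrability of $(s_n)_+$,
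\[
\liminf\int_{E_n}\psi s_n\ge\int\psi S .
\]
Apply Jensen's inequality to the measure $1_{E_n}\psi$, whose mass tends to one. The monotonicity of $\Gamma$ then gives
\[
\int\psi\,d\gamma\ge\Gamma\Big(\int\psi S,\int\psi r,\int\psi\,d\mu\Big).
\]
Let $\psi$ shrink to a point. By Lebesgue's differentiation theorem, the absolutely continuous part of $\gamma$ has density at least $\Gamma(S,r,w)$ almost everywhere. The lower limit in the lemma is at least $\int g\,d\gamma$, so the assertion follows. $\hfill\Box$

\begin{thebibliography}{99}

\bibitem{Al} N.J. Alves, From nonisothermal BGK to Euler Maxwellians via relative entropy. arXiv:2603.25487.

\bibitem{BM} C. Baranger, C. Mouhot, Explicit spectral gap estimates for the linearized Boltzmann and Landau operators with hard potentials. Rev. Mat. Iberoam. 21 (2005), 819--841.

\bibitem{BGL} C. Bardos, F. Golse, C.D. Levermore, Fluid dynamic limits of kinetic equations I, II. J. Statist. Phys. 63 (1991), 323--344; Comm. Pure Appl. Math. 46 (1993), 667--753.

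\bibitem{Bo} J.-M. Bony, Solutions globales born\'ees pour les mod\`eles discrets de l'\'equation de Boltzmann en dimension 1 d'espace. Journ\'ees \'Equations aux d\'eriv\'ees partielles (1987), Exp. XVI.

\bibitem{BD} F. Bouchut, L. Desvillettes, A proof of the smoothing properties of the positive part of Boltzmann's kernel. Rev. Mat. Iberoam. 14 (1998), 47--61.

\bibitem{Ca} R.E. Caflisch, The fluid dynamic limit of the nonlinear Boltzmann equation. Comm. Pure Appl. Math. 33 (1980), 651--666.

\bibitem{Ce} C. Cercignani, A remarkable estimate for the solutions of the Boltzmann equation. Appl. Math. Lett. 5 (1992), no. 5, 59--62.

\bibitem{CKK} M. Choe, M.-J. Kang, C. Kim, Hydrodynamic limit of the Boltzmann equation toward generic Riemann solutions with shocks. arXiv:2605.24392.

\bibitem{Da} C.M. Dafermos, The second law of thermodynamics and stability. Arch. Rational Mech. Anal. 70 (1979), 167--179.

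\bibitem{Di} R.J. DiPerna, Uniqueness of solutions to hyperbolic conservation laws. Indiana Univ. Math. J. 28 (1979), 137--188.

\bibitem{DL} R.J. DiPerna, P.-L. Lions, On the Cauchy problem for Boltzmann equations: global existence and weak stability. Ann. of Math. 130 (1989), 321--366.

\bibitem{DL2} R.J. DiPerna, P.-L. Lions, Global solutions of Boltzmann's equation and the entropy inequality. Arch. Rational Mech. Anal. 114 (1991), 47--55.

\bibitem{El} T. Elmroth, Global boundedness of moments of solutions of the Boltzmann equation for forces of infinite range. Arch. Rational Mech. Anal. 82 (1983), 1--12.

\bibitem{GD} \emph{Gas dynamics from the Boltzmann equation}. Preprint, arXiv:2612.37304.

\bibitem{GS} F. Golse, L. Saint-Raymond, The Navier--Stokes limit of the Boltzmann equation for bounded collision kernels. Invent. Math. 155 (2004), 81--161.

\bibitem{GJJ} Y. Guo, J. Jang, N. Jiang, Acoustic limit for the Boltzmann equation in optimal scaling. Comm. Pure Appl. Math. 63 (2010), 337--361.

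\bibitem{HWY} F.M. Huang, Y. Wang, T. Yang, Hydrodynamic limit of the Boltzmann equation with contact discontinuities. Comm. Math. Phys. 295 (2010), 293--326.

\bibitem{HWWY} F.M. Huang, Y. Wang, Y. Wang, T. Yang, The limit of the Boltzmann equation to the Euler equations for Riemann problems. SIAM J. Math. Anal. 45 (2013), 1741--1811.

\bibitem{La} M. Lachowicz, On the initial layer and the existence theorem for the nonlinear Boltzmann equation. Math. Methods Appl. Sci. 9 (1987), 342--366.

\bibitem{LY} T.-T. Li, W.-C. Yu, \emph{Boundary value problems for quasilinear hyperbolic systems}. Duke University Mathematics Series V, 1985.

\bibitem{Li} P.-L. Lions, Compactness in Boltzmann's equation via Fourier integral operators and applications I, II. J. Math. Kyoto Univ. 34 (1994), 391--427, 429--461.

\bibitem{LM} P.-L. Lions, N. Masmoudi, From the Boltzmann equations to the equations of incompressible fluid mechanics I, II. Arch. Ration. Mech. Anal. 158 (2001), 173--193, 195--211.

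\bibitem{Lu} X. Lu, Conservation of energy, entropy identity, and local stability for the spatially homogeneous Boltzmann equation. J. Statist. Phys. 96 (1999), 765--796.

\bibitem{Mc} R.J. McCann, A convexity principle for interacting gases. Adv. Math. 128 (1997), 153--179.

\bibitem{MW} S. Mischler, B. Wennberg, On the spatially homogeneous Boltzmann equation. Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 16 (1999), 467--501.

\bibitem{Ni} T. Nishida, Fluid dynamical limit of the nonlinear Boltzmann equation to the level of the compressible Euler equation. Comm. Math. Phys. 61 (1978), 119--148.

\bibitem{SR} L. Saint-Raymond, \emph{Hydrodynamic limits of the Boltzmann equation}. Lecture Notes in Mathematics 1971, Springer, 2009.

\bibitem{UA} S. Ukai, K. Asano, The Euler limit and initial layer of the nonlinear Boltzmann equation. Hokkaido Math. J. 12 (1983).

\bibitem{WWZ} G.F. Wang, Y. Wang, J.W. Zhou, Hydrodynamic limit of the Boltzmann equation to the planar rarefaction wave in three dimensional space. arXiv:1910.05890.

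\bibitem{XZ} Z.P. Xin, H.H. Zeng, Convergence to the rarefaction waves for the nonlinear Boltzmann equation and compressible Navier--Stokes equations. J. Differential Equations 249 (2010), 827--871.

\bibitem{Yu} S.-H. Yu, Hydrodynamic limits with shock waves of the Boltzmann equation. Comm. Pure Appl. Math. 58 (2005), 409--443.

\bibitem{Zh} Y. Zhu, Unconditional pointwise bounds for the hard-sphere Boltzmann equation in space dimension one. arXiv:2612.02164.

\end{thebibliography}
\end{document}
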